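\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\ev}{\operatorname{ev}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\title[Rational curves on general hypersurfaces of index two]{Rational curves of every degree on general hypersurfaces of index two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^n$ be a general hypersurface of degree $n-1\geq 3$. For $e$ below a bound roughly linear in $n$, Tseng proved that the evaluation map $\M_{0,1}(X,e)\to X$ is flat and that $\M_{0,0}(X,e)$ has two components, both of the expected dimension. We give a short proof that requires no upper bound on $e$. The dimension estimate rests on the fact that a polynomial in one variable which omits a value is constant.
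\end{abstract}

\maketitle

\section{Introduction}

Coskun, Harris, and Starr made the following prediction about rational curves on Fano hypersurfaces.

\begin{Conj}[{\cite[Conjectures 1.3 and 1.4]{CS}}]\label{conj}
Let $n\geq 4$ and let $X\subset\PP^n$ be a general hypersurface of degree $d\leq n$. For every $e\geq1$, the smooth rational curves of degree $e$ on $X$ form an irreducible family of dimension $e(n+1-d)+n-4$. When $d<n$, the morphism $\ev:\M_{0,1}(X,e)\to X$ is flat.
\end{Conj}

Harris, Roth, and Starr \cite{HRS} treated $d<(n+1)/2$, Beheshti and Kumar \cite{BK} reached about $2n/3$, and Riedl and Yang \cite{RY} settled $d\leq n-2$. For $d=n-1$, Tseng \cite{T1} stated the theorem below under the additional hypothesis\footnote{We quote the arXiv version. The inequality derived in its proof gives the smaller range with $2n^2-2n-15$ under the root. Theorem \ref{main} covers both ranges.}
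\[
e<n-\frac{1+\sqrt{n^2-n-15}}{2}.
\]
Ran \cite{Ran} later used degenerations of $\PP^n$ to study irreducibility of the family of rational curves when $e<d$. We give a simpler proof of Tseng's theorem, which also removes the hypothesis on $e$.

\begin{Thm}\label{main}
Let $n\geq4$ and $e\geq1$, and let $X\subset\PP^n$ be a general hypersurface of degree $n-1$ over an algebraically closed field of characteristic zero. Then $\ev:\M_{0,1}(X,e)\to X$ is flat, and $\M_{0,0}(X,e)$ is a local complete intersection stack of pure dimension $2e+n-4$. For $e\geq2$ it has exactly two irreducible components. One parameterizes the degree $e$ covers of lines, and a general point of the other is an embedding of $\PP^1$.
\end{Thm}

In particular, Conjecture \ref{conj} holds for $d=n-1$. The argument also reproves the case $d\leq n-2$, and one open set of hypersurfaces works for all $e$; see Remarks \ref{lower} and \ref{uniform}.

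\subsection{Methods}
The proof in \cite{T1} applies bend and break in families of possibly singular hypersurfaces, following \cite{RY}. It starts from the codimension estimates of \cite{T2} and loses some codimension each time $e$ increases. We need neither bend and break nor those estimates, and we induct on the degree of the hypersurface instead.

We show that every point $p$ of a general $X$ lies on an affine $d$-plane whose intersection with $X$ contains no polynomial curve of degree at most $e$ through $p$. The parameterized rational curves through $p$ lie in a weighted cone, a pointed version of the coefficient space used in \cite{BV}. Our $d$-plane gives a linear space meeting this cone only at its vertex, which bounds the dimension. The plan of adding one homogeneous part of the equation at a time, while keeping the bad locus in codimension at least $n$, is the one used for lines in \cite[\S2]{HRS}. What makes it work for all $e$ is Lemma \ref{omit}, combined with a weak form of Green's hyperplane restriction theorem \cite{Gr}, which we prove.

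To find the components, we observe that a general fiber of $\ev$ is normal, so that only its connected components need to be counted. Hartshorne's connectedness theorem, applied to the same cone, produces a reducible curve in each of them. The other ideas in this part are borrowed. Gluing and sliding curves to reach a union of lines goes back to \cite{HRS} (see also \cite{RY,LT}), and the final exchange of lines is Tseng's. The normality argument is standard; compare \cite{dJS}. Tseng's analysis of conics is replaced by a shorter computation with pairs of lines, which uses the same principle as \cite[V.4.3]{Ko} and \cite{T1}.

\subsection{Outline}
Section \ref{conv} fixes notation and lists the classical results we use. Section \ref{flat} proves flatness for every $d\leq n-1$. Section \ref{irr} determines the components of a general fiber of $\ev$ and deduces Theorem \ref{main}.

\section{Conventions}\label{conv}

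The ground field is algebraically closed of characteristic zero. We fix $e\geq1$, and $X\subset\PP^n$ is a smooth hypersurface of degree $2\leq d\leq n-1$ and index $r=n+1-d\geq2$. We write $M_k(p)$ for the fiber of $\ev:\M_{0,1}(X,k)\to X$ over $p$. Besides textbook commutative algebra, we use the following facts.

\begin{enumerate}
\item[(A)] The stack $\M_{0,m}(\PP^n,e)$ is smooth, proper, irreducible and Deligne--Mumford, of dimension $(n+1)e+n-3+m$. Inside it, $\M_{0,m}(X,e)$ is the zero locus of a section of a vector bundle of rank $de+1$. The forgetful map $\M_{0,m+1}(X,e)\to\M_{0,m}(X,e)$ is the universal curve. The stack $M_e(p)$ is smooth at $u:(C,x)\to X$ if $H^1(C,u^*T_X(-x))=0$. See \cite{FP,HRS}.
\item[(B)] There is a dense open set $X^\circ\subset X$ such that every $u:\PP^1\to X$ of degree at most $e$ whose image meets $X^\circ$ is free, that is, $u^*T_X$ is globally generated \cite[II.3.10--11]{Ko}.
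\item[(C)] The lines on a general hypersurface of degree $n-1\geq3$ form an irreducible variety of dimension $n-2$ \cite[V.4.3]{Ko}.
\item[(D)] A connected Cohen--Macaulay scheme of finite type remains connected after a closed subset of codimension at least $2$ is removed \cite{Ha}.
\item[(E)] A finite surjective morphism from a normal irreducible variety to a projective space is an isomorphism if it is \'etale in codimension $1$. This is purity of the branch locus together with simple connectedness of projective space \cite[X.3.1, XI.1.1]{SGA}.
\end{enumerate}

\section{Flatness}\label{flat}

This section establishes the following statement.

\begin{Thm}\label{flatthm}
Let $X$ be general of degree $d\leq n-1$. Then $\ev:\M_{0,1}(X,e)\to X$ is flat, and its fibers are local complete intersections of pure dimension $re-2$. In every fiber, the maps whose domain has $\delta$ nodes have codimension at least $\delta$. The stack $\M_{0,0}(X,e)$ is a local complete intersection of pure dimension $re+n-4$.
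\end{Thm}

\subsection{Anisotropic polynomials}
Let $S_j$ be the space of forms of degree $j$ in $x_1,\dots,x_n$. Then $V_j=S_1\oplus\dots\oplus S_j$ is the space of polynomials of degree at most $j$ vanishing at the origin of $\A^n$.

\begin{Def}
An \emph{arc} in a linear subspace $\Pi\subset\A^n$ is a map $a(t)=v_1t+\dots+v_et^e$ with all $v_i\in\Pi$. A polynomial $f\in V_j$ is \emph{anisotropic} on $\Pi$ if the only arc in $\Pi$ with $f(a(t))\equiv0$ is $a=0$. Let $Z_j\subset V_j$ be the set of polynomials that are anisotropic on no subspace of dimension $j$.
\end{Def}

The nonzero arcs in $\A^n$, taken up to rescaling $t$, form a weighted projective space. Since this space is proper, anisotropy is an open condition on the pair $(f,\Pi)$. In particular, $Z_j$ is closed.

\subsection{Two lemmas}
The first lemma gains one dimension at the cost of one degree.

\begin{Lem}\label{omit}
Let $L$ be a linear form, and suppose $g\in V_{j-1}$ is anisotropic on $\Pi\cap\{L=0\}$. Then $g+h$ is anisotropic on $\Pi$ for some $h\in S_j$.
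\end{Lem}

\begin{proof}
Write $g=g_1+\dots+g_{j-1}$ with $g_i\in S_i$, and set
\[
h=L^j-\sum_{i=1}^{j-1}g_iL^{j-i}.
\]
Then $g+h$ equals $1$ on $\{L=1\}$ and equals $g$ on $\{L=0\}$. If $g+h$ vanishes along an arc $a$ in $\Pi$, the polynomial $L(a(t))$ omits the value $1$. It is therefore constant, equal to $L(a(0))=0$. So $a$ lies in $\Pi\cap\{L=0\}$ and $g$ vanishes along it, which gives $a=0$.
\end{proof}

The second lemma is the consequence of Green's theorem that we need.

\begin{Lem}\label{green}
Let $1\leq j\leq n$, and let $B\subset S_j$ be a closed subset of codimension at most $j(n-j)$. For a general subspace $\Pi$ of dimension $j$, the restrictions $h|_\Pi$ with $h\in B$ are dense in the space of forms of degree $j$ on $\Pi$.
\end{Lem}

\begin{proof}
Let $W\subset S_j$ be the tangent space at a smooth point of a largest component of $B$. It suffices to show that $W$ surjects onto the forms on $\Pi$, which is an open condition on $\Pi$. We claim that, for any linear subspace $W\subset S_j$, restriction to a suitable hyperplane either is surjective on $W$ or lowers its codimension by at least $j$. Applying the claim $n-j$ times proves the lemma.

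The restriction of $W$ to $\{L=0\}$ has the same codimension as $W_L=W+LS_{j-1}$ has in $S_j$. So we may assume $W_L\neq S_j$ for all $L$. Choose general linear forms $L_0,\dots,L_j$ and put $P_i=\prod_{k\neq i}L_k$. Products of linear forms span $S_j$, and the factors of $P_i$ are general and independent of $L_i$, so $P_i\notin W_{L_i}$. On the other hand, $P_k\in W_{L_i}$ for $k\neq i$. Hence $P_0,\dots,P_j$ are linearly independent modulo $W$. As $P_1,\dots,P_j\in W_{L_0}$, we get $\dim W_{L_0}\geq\dim W+j$.
\end{proof}

\subsection{Codimension of the bad locus}

\begin{Prop}\label{codim}
For $0\leq j\leq n-1$, the codimension of $Z_j$ in $V_j$ is at least $n$.
\end{Prop}

\begin{proof}
We induct on $j$, starting from $Z_0=\emptyset$. Since $V_j=V_{j-1}\oplus S_j$, it is enough to fix $g\in V_{j-1}\setminus Z_{j-1}$ and show that
\[
B=\{h\in S_j: g+h\in Z_j\}
\]
has codimension at least $n$. By openness, a general subspace $\Pi$ of dimension $j$ contains a hyperplane on which $g$ is anisotropic. By Lemma \ref{omit}, the forms $h'$ of degree $j$ on $\Pi$ for which $g|_\Pi+h'$ is anisotropic make up a nonempty open set. No element of $B$ restricts into this set. By Lemma \ref{green}, the codimension of $B$ is greater than $j(n-j)\geq n-1$.
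\end{proof}

\subsection{From arcs to stable maps}
Given $p\in X$, choose a standard affine chart containing $p$ and translate $p$ to the origin. In the resulting homogeneous coordinates $p=[1:0:\dots:0]$. Let $F$ be the equation of $X$ and let $f=F(1,x_1,\dots,x_n)\in V_d$.

For $k\geq1$, the tuples $(a_0,\dots,a_n)$ of polynomials in $t$ of degree at most $k$, with value $(1,0,\dots,0)$ at $t=0$, form an affine space $\A^{(n+1)k}$. Let $Q_k(p)$ be the subscheme defined by $F(a_0,\dots,a_n)\equiv0$. The constant term vanishes automatically, so $Q_k(p)$ is cut out by $dk$ equations. The degree $k$ maps $\PP^1\to X$ sending $0$ to $p$ form an open subset $Q_k^\circ(p)\subset Q_k(p)$.

\begin{Prop}\label{cone}
Let $X$ be general. For every $p\in X$ and $1\leq k\leq e$, the scheme $Q_k(p)$ is a connected complete intersection of dimension $rk$.
\end{Prop}

\begin{proof}
Fix a standard chart. The pairs $(p,F)$ with $F(p)=0$ and $f\in Z_d$ are parameterized by $\A^n\times Z_d$. By Proposition \ref{codim}, this has dimension at most $\dim V_d$, whereas the space of all $F$ has dimension $\dim V_d+1$. Thus, for general $X$ and every $p\in X$, the polynomial $f$ is anisotropic on some subspace $\Pi$ of dimension $d$.

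Rescaling $t$ preserves each irreducible component of $Q_k(p)$ and contracts it to the constant tuple $o=(1,0,\dots,0)$. So every component contains $o$, and $Q_k(p)$ is connected. The tuples for which $a_0=1$ and $(a_1,\dots,a_n)$ is an arc in $\Pi$ form a linear space of dimension $dk$. By anisotropy it meets $Q_k(p)$ only at $o$. Hence every component has dimension at most $(n+1)k-dk=rk$. The number of equations gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flatthm}]
Consider the maps in $M_e(p)$ with a given dual tree having $\delta$ edges, and with given degrees on the components. Build such a map one component at a time, moving outward from the marked point. Each component has one special point whose image is already determined, and some number $m$ of further nodes. If its degree $k$ is positive, it depends on at most $rk-2+m$ parameters, by Proposition \ref{cone} and because $\operatorname{Aut}(\PP^1,0)$ has dimension $2$. If it is contracted, it depends on $m-2$ parameters, which is the same formula with $k=0$. Summing over the $\delta+1$ components bounds the dimension by
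\begin{equation}\label{count}
re-2(\delta+1)+\delta=re-2-\delta .
\end{equation}

Thus $\dim\M_{0,1}(X,e)\leq re+n-3$, and so $\dim\M_{0,0}(X,e)\leq re+n-4$. By (A), both stacks are local complete intersections of exactly these dimensions. Now $\ev$ has Cohen--Macaulay source, smooth target, and fibers of dimension $re-2$. It is therefore flat, with local complete intersection fibers. The fibers are nonempty, since the lines through $p$ are defined in $\PP^{n-1}$ by the $d\leq n-1$ homogeneous parts of $f$.
\end{proof}

\section{Irreducible components}\label{irr}

\subsection{Lines meeting a line}

\begin{Prop}\label{lines}
Let $d=n-1\geq3$, fix a line $\ell\subset\PP^n$, and let $X$ be general among the hypersurfaces containing $\ell$. The lines $m\neq\ell$ on $X$ that meet $\ell$ form a connected projective curve $\Gamma_\ell$.
\end{Prop}

\begin{proof}
Let $\PP_\ell$ be the projective space of hypersurfaces containing $\ell$. Let $I$ be the variety of triples $(\Lambda,m,X)$, where $\Lambda\supset\ell$ is a plane, $m\subset\Lambda$ is a line, and $X\in\PP_\ell$ contains the conic $\ell+m\subset\Lambda$. The pairs $(\Lambda,m)$ form a $\PP^2$-bundle over $\PP^{n-2}$, and each imposes $d$ independent linear conditions on $\PP_\ell$. So $I$ is smooth, projective and irreducible, of dimension $\dim\PP_\ell+1$. The locus $m=\ell$ has codimension $2$, so it misses the general fiber of $\pi:I\to\PP_\ell$. That fiber is therefore $\Gamma_\ell$.

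We claim that $\pi$ is smooth outside codimension $2$. Fix $(\Lambda,m)$ with $m\neq\ell$. Choose coordinates in which $\Lambda=\{x_3=\dots=x_n=0\}$, with $\ell$ and $m$ given in $\Lambda$ by $x_1=0$ and $x_2=0$. A hypersurface containing both lines has an equation
\[
x_1x_2G+x_3F_3+\dots+x_nF_n,
\]
where $G$ and the $F_i$ are arbitrary forms of degrees $d-2$ and $d-1$. Nearby planes are given by $x_i=c_ix_1$ for $i\geq3$, and nearby lines in them by $x_2=b_0x_0+b_1x_1$. Substituting and dividing by $x_1$, we find that the tangent space to the fiber of $\pi$ is the kernel of
\[
(b,c)\longmapsto (b_0x_0+b_1x_1)\,G|_m+\sum_{i=3}^n c_iF_i|_m .
\]
So $\pi$ is smooth at our point if this map is onto the $d$-dimensional space of binary forms of degree $d-1$. The condition $G|_m=0$ has codimension $d-1\geq2$. If $G|_m\neq0$, surjectivity fails only when the $d-1$ forms $F_i|_m$ do not span the $(d-2)$-dimensional quotient by the multiples of $G|_m$. This has codimension $2$, which proves the claim.

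In particular, $\pi$ is surjective. Let $I\to Y\to\PP_\ell$ be its Stein factorization, so that $Y$ is normal and irreducible. If the smooth locus of $Y$ contained a ramification divisor, its preimage in $I$ would be a divisor along which $\pi$ is not smooth. Hence $Y=\PP_\ell$ by (E), and the fibers of $\pi$ are connected.
\end{proof}

\subsection{Normality and breaking}
In this subsection and the next, $X$ has any degree $d\leq n-1$ and satisfies the conclusion of Proposition \ref{cone}. It then satisfies that of Theorem \ref{flatthm} in all degrees up to $e$.

\begin{Lem}\label{normal}
For $p\in X^\circ$, the stack $M_e(p)$ is normal. Its connected components are therefore irreducible.
\end{Lem}

\begin{proof}
By Theorem \ref{flatthm} and Serre's criterion, it suffices to prove smoothness in codimension $1$, and we may ignore domains with two or more nodes. A map with irreducible domain is free by (B), hence a smooth point by (A).

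Suppose the domain of $u$ is $C_1\cup C_2$, with node $q$ and marked point $x\in C_1$. By stability neither component is contracted. Only finitely many points of $C_1$ map outside $X^\circ$, so the condition $u(q)\notin X^\circ$ costs one more parameter in \eqref{count} and has codimension at least $2$. If $u(q)\in X^\circ$, both components are free. Then $u^*T_X(-x)$ is an extension of $u^*T_X|_{C_1}(-x)$ by $u^*T_X|_{C_2}(-q)$, so its $H^1$ vanishes.
\end{proof}

\begin{Lem}\label{break}
For $p\in X$ and $2\leq k\leq e$, every connected component $K$ of $M_k(p)$ contains a map with reducible domain.
\end{Lem}

\begin{proof}
The tuples with $a_1=\dots=a_n=0$ form a closed subset of $Q_k(p)$ of dimension $k$, hence of codimension $(r-1)k\geq2$. Its complement $Q'$ is connected by (D) and Proposition \ref{cone}. After common factors are cancelled, each point of $Q'$ defines a nonconstant map $\PP^1\to X$, whose degree is less than $k$ unless the point lies in $Q_k^\circ(p)$. A linearly parameterized line through $p$ shows that $Q'\neq Q_k^\circ(p)$.

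Let $U$ be the preimage of $K$ under $Q_k^\circ(p)\to M_k(p)$. It is open and closed in $Q_k^\circ(p)$, and we may assume it is nonempty. Since $Q'$ is connected, $U$ is not closed in $Q'$. So some one-parameter family in $U$ tends to a tuple defining a map of degree $j$ with $0<j<k$. The stable limit of this family lies in $K$. Stable reduction contracts only components on which the map is constant, so the limit has a component of degree $j$. Its domain is therefore reducible.
\end{proof}

\subsection{Sums of components}
For $u\in M_i(p)$ and $v\in M_j(p)$, define $u\vee v\in M_{i+j}(p)$ by attaching both marked points to a contracted $\PP^1$ that carries a new marked point. This is a morphism $M_i(p)\times M_j(p)\to M_{i+j}(p)$, so it defines an addition on connected components. The addition is commutative. It is associative because $(u\vee v)\vee w$ and $u\vee(v\vee w)$ belong to one family over $\M_{0,4}\cong\PP^1$. We use the same letter for a line through $p$ and for its connected component in $M_1(p)$.

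\begin{Prop}\label{sum}
For $p\in X$ and $1\leq k\leq e$, every connected component $K$ of $M_k(p)$ is a sum of $k$ lines through $p$.
\end{Prop}

\begin{proof}
For $u:(C,x)\to X$ in $M_i(p)$, attaching a pointed curve $v$ at a point $q\in C$ defines a morphism
\[
\gamma_u:C\times_X\M_{0,1}(X,j)\longrightarrow M_{i+j}(p).
\]
Here $C$ is viewed as the fiber of $\M_{0,2}(X,i)\to\M_{0,1}(X,i)$ over $u$, so a contracted component is inserted when $q$ is a special point. In particular, $\gamma_u(x,v)=u\vee v$.

Let $k\geq2$, and use Lemma \ref{break} to choose a map in $K$ with reducible domain. Its dual tree has at least two leaves, and by stability no leaf is contracted. Splitting off an unmarked leaf writes the map as $\gamma_u(q,v)$ with $i,j\geq1$ and $i+j=k$. The source of $\gamma_u$ is proper over the connected curve $C$, and flat by Theorem \ref{flatthm}. So each of its connected components surjects onto $C$, and the one containing $(q,v)$ contains a point $(x,v')$. Thus $u\vee v'\in K$, and we conclude by induction on $k$.
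\end{proof}

\subsection{The general fiber}

\begin{Thm}\label{fiber}
Let $d=n-1\geq3$ and $e\geq2$. For general $X$ and general $p\in X$, the open substack of $M_e(p)$ of maps whose image is not a line is nonempty and irreducible.
\end{Thm}

\begin{proof}
By the theorems of Bertini and B\'ezout, exactly $d!\geq6$ lines pass through $p$. The variety of triples $p\in\ell\subset X$ is irreducible and generically finite over the variety of pairs $p\in X$. Hence Proposition \ref{lines} applies to each line $\ell$ through $p$.

Sending $m$ to $\gamma_\ell(\ell\cap m,m)$ maps the connected curve $\Gamma_\ell$ to $M_2(p)$. So $\ell+m=\ell+m'$ for all lines $m,m'\neq\ell$ through $p$. By commutativity, all sums of two distinct lines equal a single component $c$. Given lines $\ell,\ell'$ through $p$, choose a line $m$ through $p$ different from both. Then
\[
c+\ell=m+\ell'+\ell=c+\ell'.
\]
A sum of $e$ lines that are not all equal has the form $c+\ell_3+\dots+\ell_e$. By the displayed identity, all such sums are the same component $K$, which is irreducible by Lemma \ref{normal}.

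By Proposition \ref{sum}, any other component has the form $e\ell$. The maps in $M_e(p)$ with image $\ell$ form a fiber of $\M_{0,1}(\ell,e)\to\ell$, which is closed of pure dimension $2e-2$. This fiber is thus a union of components of $M_e(p)$, and it contains $e\ell$. So the maps whose image is not a line form an open substack of $K$. It contains $\ell\vee m\vee\dots\vee m$ for $m\neq\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{flatthm} with $r=2$ gives everything except the description of the components. Let $e\geq2$. The maps whose image is a line form a closed locus $N\subset\M_{0,0}(X,e)$, fibered over the variety of lines with fiber $\M_{0,0}(\PP^1,e)$. By (A) and (C), $N$ is irreducible of dimension $(n-2)+(2e-2)$, so it is a component.

Take two nonempty open substacks of the complement of $N$. Since $\ev$ is flat, their preimages in $\M_{0,1}(X,e)$ both meet a general fiber $M_e(p)$. By Theorem \ref{fiber} they meet each other. The complement of $N$ is nonempty by the same theorem, so it is irreducible. Its closure $R$ is the only other component.

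By Theorem \ref{flatthm}, a general point of $R$ has domain $\PP^1$. Being a closed immersion is an open condition, so it remains to find one closed immersion in $R$. Take a general line $\ell\subset X$ and an irreducible curve $\Gamma\subset\Gamma_\ell$. If every two lines of $\Gamma$ met, they would all pass through one point or sweep out a plane in $X$. In both cases some point would lie on infinitely many lines of $X$, contrary to Theorem \ref{flatthm} in degree $1$. Hence $e-1$ general lines of $\Gamma$ are pairwise disjoint. Their union with $\ell$ is an embedded nodal curve of genus $0$ and degree $e$. It is not in $N$, so it is in $R$.
\end{proof}

\begin{Rem}\label{lower}
If $d\leq n-2$, then $M_1(p)$ is a complete intersection of positive dimension in $\PP^{n-1}$, so it is connected. By Proposition \ref{sum} and Lemma \ref{normal}, $M_e(p)$ is irreducible for general $p$. Flatness then shows that $\M_{0,0}(X,e)$ is irreducible, which recovers the theorem of \cite{RY}.
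\end{Rem}

\begin{Rem}\label{uniform}
The open set of hypersurfaces can be chosen independently of $e$, by the threshold degree argument of \cite{HRS}. Suppose that $e>n$ and that $X$ satisfies Theorem \ref{flatthm} in all degrees below $e$. The count \eqref{count} still bounds the locus of reducible domains in $M_e(p)$ by $re-3$. Every irreducible component of $M_e(p)$ has dimension at least $re-2\geq\dim X$, so bend and break shows that it meets the boundary divisor of $\M_{0,1}(\PP^n,e)$. Its dimension is therefore $re-2$. The tuples in $Q_e(p)$ defining maps of degree $j$ then have dimension at most $rj+(e-j)$, so Proposition \ref{cone} also holds in degree $e$. The other genericity conditions on $X$ concern only lines.
\end{Rem}

\end{document}
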